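# Iterative proportional fitting converges under a finite entropy condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the iterative proportional fitting procedure (Sinkhorn's algorithm) converges, in relative entropy and in total variation, as soon as one feasible measure has finite entropy. The measurable space, the reference measure and the number of marginals are arbitrary. This settles a conjecture that goes back to Ireland and Kullback (1968). For two marginals and a reference measure with a density we remove the entropy condition too: the procedure converges if and only if some coupling is absolutely continuous with respect to the reference measure. This also solves the Schrödinger system for all positive measurable transition densities. Two counterexamples show that the entropy condition cannot be removed for singular reference measures or for three marginals.

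## 1. Introduction

Léonard [16] studies the Feynman–Kac measures

$$P=f(X_0)\exp\Big(\int_0^T V(t,X_t)\,dt\Big)\,g(X_T)\,R,\tag{1}$$

with no assumption on $f,g,V$ beyond finite entropy. His main motivation is the Schrödinger problem. There the data are the marginals of $P$, and $f,g$ must be found by solving the Schrödinger system. The standard method is iterative proportional fitting. Whether it converges under finite entropy alone is an old open problem.

### The problem

Let $(\Omega,\mathcal F,R)$ be a probability space. For $i\in I=\{1,\dots,N\}$, let $\mathcal F_i\subset\mathcal F$ be a σ-algebra and $\mu_i$ a probability measure on $\mathcal F_i$. Write $Q^i$ for the restriction of a probability measure $Q$ to $\mathcal F_i$, and $H$ for relative entropy. Put

$$\mathcal C=\{Q:\ Q^i=\mu_i\text{ for all }i\},\qquad H^*=\inf_{Q\in\mathcal C}H(Q|R).$$

This covers coordinate marginals, overlapping marginals, time marginals of a process, and arbitrary push-forward constraints. If $H^*<\infty$, the infimum is attained at a unique $P^*$, the *I-projection* of $R$ [6].

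Given indices $i_1,i_2,\dots$, the *iterative proportional fitting procedure* (IPFP) is

$$P_0=R,\qquad P_k=\rho_kP_{k-1},\qquad \rho_k=\frac{d\mu_{i_k}}{dP_{k-1}^{\,i_k}}.\tag{2}$$

It is *well defined* if all these derivatives exist. Unless stated otherwise, the order is cyclic: $1,\dots,N,1,\dots,N,\dots$

### Previous results

The procedure is due to Deming and Stephan [7]. Ireland and Kullback [11, 14] extended it to densities, but their convergence argument was incomplete. Csiszár [6] proved convergence for finite $\Omega$. Rüschendorf [22] records the conjecture "that also in the general case the IPFP converges to the minimum discrimination projection". The best results I know of are the following.

*Two marginals, with $R\propto e^{-c}\mu\otimes\nu$.*

- Rüschendorf [22] proved convergence under conditions that essentially bound $c$ from above in one variable.
- Nutz and Wiesel [21] proved convergence in total variation for continuous $c\ge0$ with $e^{\beta c}\in L^1(\mu\otimes\nu)$ for some $\beta>0$. Weak convergence is known for more general continuous costs [20].
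- Ghosal and Nutz [10] proved convergence in entropy, with a rate, under uniform exponential moment bounds on the potentials. Exponential rates hold under further structure; see for instance [5].

*Several marginals.*

- Bounded costs are treated by Di Marino and Gerolin [8] and by Carlier [4]. Eckstein and Lakhal [9] extend exponential convergence to other linear constraints under geometric conditions.
- Noble et al. [19] use conditions of Rüschendorf's type. Bhattacharya [3] studies a modified algorithm under additional assumptions.
- Two papers of 2026 treat general push-forward constraints, both under hypotheses on the iterates themselves. Shi and Estep [24] assume that the $\rho_k$ are uniformly bounded and that the potentials are uniformly integrable. Jiang et al. [26] assume that, along a subsequence, the entropy of the iterates approaches the sum of the entropies of the steps.

### New results

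Write $\|P-Q\|=\sup_A|P(A)-Q(A)|$. The main theorem proves the conjecture with no additional hypothesis.

**Theorem 1.** *If $H^*<\infty$, the IPFP is well defined and*

$$H(P^*|P_n)\to0,\qquad \|P_n-P^*\|\to0.$$

*This holds for the cyclic order and, more generally:*

- *(a) if for some $D$ every index occurs in every $D$ consecutive steps;*
- *(b) for the greedy order, in which $i_{n+1}$ maximises $H(\mu_i|P_n^i)$;*
- *(c) almost surely, for i.i.d. indices whose law has full support;*
- *(d) for countably many constraints, $I=\{1,2,\dots\}$, if the $j$-th sweep visits $1,\dots,N_j$, where $N_j\uparrow\infty$ and $\sum_j (jN_j^3)^{-1}=\infty$.*

*Moreover, whenever the cyclic IPFP is well defined, $\sum_{k\ge1}H(P_k|P_{k-1})=H^*$ in $[0,\infty]$.*

In the classical setting of bivariate densities we obtain a necessary and sufficient condition.

**Theorem 2.** *Let $\mu,\nu$ be probability measures on measurable spaces $\mathsf X,\mathsf Y$, and let $\mathcal C$ be the set of their couplings. Suppose $R\ll\lambda_1\otimes\lambda_2$ for some σ-finite measures $\lambda_1,\lambda_2$.*

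- *(a) The IPFP is well defined and converges in total variation if and only if some $Q\in\mathcal C$ satisfies $Q\ll R$. The limit then belongs to $\mathcal C$.*
- *(b) If $\mu\otimes\nu\ll R$, there is exactly one coupling of the form $f(x)g(y)R$ with $f,g$ measurable and $[0,\infty)$-valued. It is the limit of the IPFP.*

For example, Sinkhorn's algorithm for the quadratic cost converges in total variation for every pair of marginals on $\mathbb R^d$. It converges in entropy if they have second moments. For this cost, [10, 21] require sub-Gaussian marginals.

Part (b) solves the Schrödinger system without continuity, boundedness or finite entropy. Earlier existence theorems assume a continuous kernel [2, 12], finite entropy [20], or a bounded kernel with further conditions [18].

Neither structural hypothesis of Theorem 2 can be dropped.

**Theorem 3.** *In each of the following settings there is an example in which some $Q\in\mathcal C$ is equivalent to $R$, yet the IPFP has two distinct accumulation points in total variation:*

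- *(a) two marginals, both uniform on the circle;*
- *(b) three coordinate marginals on $\{0,1,2,\dots\}^3$, with $R$ charging every point.*

Section 7 gives the consequences for the measures (1).

### Method

Most earlier proofs look for compactness of, or uniform bounds on, the potentials. Our proof of Theorem 1 lets the potentials diverge. We compare two iterates $M$ steps apart, and truncate the increments of the potentials at heights of order $M$. The truncation is asymmetric, so that the truncated increments still dominate the truncated log-density. The error is $M$ times the squared marginal error, which tends to zero along a subsequence.

The use of such a subsequence is familiar from projection methods in Hilbert space [13, 23]. The new ingredient is the inequality of Proposition 5.

## 2. Preliminaries

The Hellinger distance is defined by $\mathsf d^2(P,Q)=\int(\sqrt p-\sqrt q)^2$, where $p,q$ are densities with respect to a common measure. It decreases under restriction to a sub-σ-algebra, and

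$$\tfrac12\mathsf d^2(P,Q)\le\|P-Q\|\le \mathsf d(P,Q),\qquad \mathsf d^2(P,Q)\le H(P|Q).$$

For every bounded measurable $\gamma\le\frac12$,

$$\int \gamma\,dP\le\int(\gamma+2\gamma^2)\,dQ+\mathsf d^2(P,Q).\tag{3}$$

Indeed,

$$(\sqrt p-\sqrt q)^2-\gamma p+\frac{\gamma}{1-\gamma}\,q=\Big(\sqrt{(1-\gamma)p}-\sqrt{q/(1-\gamma)}\Big)^2\ge0,$$

and $\gamma/(1-\gamma)=\gamma+\gamma^2/(1-\gamma)\le \gamma+2\gamma^2$.

In (2), choose $\rho_k$ to be $\mathcal F_{i_k}$-measurable with values in $[0,\infty)$. Then $P_k^{i_k}=\mu_{i_k}$, and $\rho_k>0$ holds $\mu_{i_k}$-a.s. Put

$$\ell_k=\log\rho_k,\qquad h_k=\int\ell_k\,d\mu_{i_k}=H(P_k|P_{k-1})=H(\mu_{i_k}|P_{k-1}^{i_k}).$$

Let $\theta(z)=e^{-z}-1+z$, a nonnegative convex function. Since $\int e^{-\ell_k}d\mu_{i_k}=P_{k-1}(\rho_k>0)\le1$, the negative part of $\ell_k$ is $\mu_{i_k}$-integrable, and

$$\int\theta(\ell_k)\,d\mu_{i_k}\le h_k.\tag{4}$$

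We recall Csiszár's Pythagorean identity [6].

**Lemma 4.** *If $Q\in\mathcal C$ and $Q\ll R$, then the IPFP is well defined for every order, $Q\ll P_n$, and*

$$H(Q|R)=H(Q|P_n)+\sum_{k\le n}h_k\quad\text{in }[0,\infty].\tag{5}$$

*Proof.* Suppose $Q\ll P_{k-1}$. Then $\mu_{i_k}\ll P_{k-1}^{i_k}$, so $\rho_k$ exists. It is positive $Q$-a.s., so $Q\ll P_k$. Now integrate

$$\log\frac{dQ}{dP_{k-1}}=\log\frac{dQ}{dP_k}+\ell_k$$

against $Q$. Both terms on the right have integrable negative parts, and $\int\ell_k\,dQ=h_k$. Induct on $k$. ∎

## 3. The key inequality

In Sections 3 and 4, $I$ may be countable. Fix finite sets $I_n\uparrow I$ with $i_1,\dots,i_n\in I_n$, taking $I_n=I$ when $I$ is finite. The marginal error is

$$e_n=\sum_{i\in I_n}\mathsf d^2(P_n^i,\mu_i).$$

**Proposition 5.** *Consider a well-defined IPFP, in any order. If $M=n-m\ge2$, then*

$$\mathsf d^2(P_n,P_m)\ \le\ \int\min\Big(\log\frac{dP_n}{dP_m},\,M\Big)\,dP_n\ \le\ 3\sum_{k=m+1}^n h_k+4Me_n.\tag{6}$$

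*Proof.* Let $Z=\rho_{m+1}\cdots\rho_n=dP_n/dP_m$. For $z>0$, the number $2(1-z^{-1/2})$ is at most $\log z$ and at most $2$. Its integral at $z=Z$ against $P_n$ equals $2-2\int\sqrt Z\,dP_m=\mathsf d^2(P_n,P_m)$. This proves the first inequality.

For the second, we may assume that $h_{m+1},\dots,h_n$ are finite. For each index $i$ used between times $m+1$ and $n$, put

$$J_i=\{k:\ m<k\le n,\ i_k=i\},\quad M_i=|J_i|,\quad \varphi_i=\sum_{k\in J_i}\ell_k,\quad \tau_i=\sum_{k\in J_i}h_k.$$

Then $\sum_iM_i=M$ and $\sum_i\varphi_i=\log Z$. The function $\varphi_i$ is $\mathcal F_i$-measurable and $\mu_i$-integrable. By convexity of $\theta$ and (4),

$$\int\varphi_i\,d\mu_i=\tau_i,\qquad \int M_i\,\theta(\varphi_i/M_i)\,d\mu_i\le\tau_i.\tag{7}$$

Define the bounded $\mathcal F_i$-measurable functions

$$\psi_i=\max\big(-M_i,\ \min(\varphi_i,2M)\big).$$

*Step 1: pointwise domination.* We claim that

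$$\min(\log Z,M)\le\sum_i\psi_i.\tag{8}$$

If every $\varphi_i\le2M$, then $\psi_i\ge\varphi_i$ for all $i$, so the sum is at least $\log Z$. Otherwise some $\psi_j$ equals $2M$, and the sum is at least $2M-\sum_{i\ne j}M_i\ge M$.

*Step 2: a scalar inequality.* For $r\ge1$, $z\in\mathbb R$ and $t=\max(-1,\min(z,2r))$,

$$t+\frac{t^2}{2r}\le z+2\theta(z).\tag{9}$$

If $z\le0$, then

$$t+\frac{t^2}{2r}\le t+\frac{t^2}2\le z+\frac{z^2}2\le z+\theta(z).$$

The middle inequality holds because either $t=z$, or $t=-1$, which minimises $s+s^2/2$.

If $z\ge0$, then $t\le z$ and

$$\frac{t^2}{2r}\le\min\Big(\frac{z^2}2,\,z\Big)\le\frac{2z^2}{2+z}\le2\theta(z).$$

For the last inequality, note that $(2+z)\theta(z)-z^2=(2+z)e^{-z}-2+z$. This vanishes at $0$ and has derivative $1-(1+z)e^{-z}\ge0$.

*Step 3: integration.* Apply (9) with $z=\varphi_i/M_i$ and $r=M/M_i$, so that $t=\psi_i/M_i$. Multiply by $M_i$ and use (7):

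$$\int\Big(\psi_i+\frac{\psi_i^2}{2M}\Big)\,d\mu_i\le3\tau_i.$$

Now apply (3) to $P_n^i$, $\mu_i$ and $\gamma=\psi_i/(4M)\le\frac12$. This gives

$$\int\psi_i\,dP_n\le3\tau_i+4M\,\mathsf d^2(P_n^i,\mu_i).$$

Sum over $i$ and use (8). ∎

## 4. Proof of Theorem 1

**Proposition 6.** *Suppose that an IPFP, in any order, is well defined and satisfies*

$$\sum_kh_k<\infty,\qquad \liminf_{n\to\infty}n\,e_n=0.$$

*Then $H^*=\sum_kh_k$, the infimum is attained at a unique $P^*$, and*

$$H(P^*|P_m)=\sum_{k>m}h_k\longrightarrow0.$$

*Proof.* Put $t_m=\sum_{k>m}h_k$, and choose $n_j\to\infty$ with $n_je_{n_j}\to0$. By (6),

$$\limsup_j\mathsf d^2(P_{n_j},P_m)\le3t_m\quad\text{for every }m.$$

Since $t_m\to0$, the triangle inequality shows that $(P_{n_j})$ is Cauchy. Let $P$ be its limit in total variation. Then $P\ll P_m$ for every $m$. Also $P\in\mathcal C$, because $e_{n_j}\to0$ and $I_n\uparrow I$.

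Fix $m$ and $K>0$. The densities $dP_{n_j}/dP_m$ converge to $dP/dP_m$ in $L^1(P_m)$. The function $z\mapsto z\min(\log z,K)$ is continuous and bounded below on $[0,\infty)$. Eventually $n_j-m\ge\max(K,2)$. So (6) and Fatou's lemma, applied along an a.e. convergent subsequence, give

$$\int\min\Big(\log\frac{dP}{dP_m},\,K\Big)\,dP\le3t_m.$$

Letting $K\to\infty$ gives $H(P|P_m)\le3t_m$.

Now take $Q=P$ in (5) and let $n\to\infty$. We get $H(P|R)=\sum_kh_k$. By (5) again, every $Q\in\mathcal C$ satisfies $H(Q|R)\ge\sum_kh_k$. Hence $P$ is a minimiser.

Finally, (5) shows that any minimiser $Q$ satisfies $H(Q|P_m)=t_m\to0$. Thus $Q$ is the total variation limit of $(P_m)$, and $Q=P$. ∎

*Proof of Theorem 1.* By Lemma 4, the procedure is well defined and $\sum_kh_k\le H^*<\infty$. It remains to check that $\liminf ne_n=0$. For this it is enough that $\sum_ne_n<\infty$.

(a) Let $n\ge D$ and $i\in I$. There is $k\in(n-D,n]$ with $P_k^i=\mu_i$. Hence

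$$\mathsf d^2(P_n^i,\mu_i)\le\mathsf d^2(P_n,P_k)\le\Big(\sum_{l=k+1}^n\sqrt{h_l}\Big)^2\le D\sum_{l=n-D+1}^nh_l.$$

So $\sum_{n\ge D}e_n\le ND^2\sum_lh_l<\infty$. This includes the cyclic order.

(b) Here $e_n\le\sum_iH(\mu_i|P_n^i)\le Nh_{n+1}$.

(c) Let $p>0$ be the smallest probability of an index. Then $\mathbb E[h_{n+1}\mid i_1,\dots,i_n]\ge p\,e_n$. Hence $\mathbb E\sum_ne_n\le H^*/p$.

(d) Take $I_n=\{1,\dots,N_j\}$ during sweep $j$. Let $n_j\le jN_j$ be the last step of that sweep, and $s_j$ the sum of the $h_k$ over it. As in (a), $e_{n_j}\le N_j^2s_j$, so $n_je_{n_j}\le jN_j^3s_j$. Since $\sum_js_j<\infty$ and $\sum_j(jN_j^3)^{-1}=\infty$, the lower limit is $0$.

For the last assertion, suppose that the cyclic IPFP is well defined. If $\sum_kh_k=\infty$, then $H^*=\infty$ by (5). Otherwise the argument in (a) and Proposition 6 apply, since neither assumes that $\mathcal C$ is nonempty. ∎

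**Remark.** The order of the arguments in $H(P^*|P_n)$ cannot be reversed in general. Let $R$ be uniform on $\{(0,0),(0,1),(1,1)\}$ and prescribe uniform marginals. Then $P^*$ vanishes at $(0,1)$ and no $P_n$ does, so $H(P_n|P^*)=\infty$ for all $n$.

## 5. Two marginals without entropy

Here $\Omega=\mathsf X\times\mathsf Y$, with the product σ-algebra. For a probability measure $P$, put

$$\delta(P)=\|P^1-\mu\|+\|P^2-\nu\|,\qquad \omega_P(s)=\sup\{P(E):(\mu\otimes\nu)(E)\le s\}.$$

If $P\ll\mu\otimes\nu$, then $\omega_P(s)\to0$ as $s\to0$.

A *scaling* of $P$ is a probability measure $e^{u(x)-v(y)}P$, with $u,v$ real-valued and measurable.

Given such a $u$ and an integer $K\ge2$, let $\mathcal T$ be the set of quantiles

$$\inf\{t:\mu(u\le t)\ge j/K\},\qquad 1\le j<K.$$

Then $|\mathcal T|<K$, and

$$\mu(u\in J)\le1/K\quad\text{for every interval $J$ disjoint from }\mathcal T.\tag{10}$$

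**Lemma 7 (the marginals converge).** *If some $Q\in\mathcal C$ satisfies $Q\ll R$, then $\delta(P_n)\to0$.*

*Proof.* Put $d_k=\mathsf d(P_k,P_{k-1})=\mathsf d(\mu_{i_k},P_{k-1}^{i_k})$. For $k\ge2$ and $i=i_{k+1}=i_{k-1}$,

$$d_{k+1}=\mathsf d(P_{k-1}^i,P_k^i)\le d_k.$$

This is the usual monotonicity of the two-marginal iteration [15, 20].

Next, $\int\rho_k^{-1/2}dQ=\int\rho_k^{1/2}dP_{k-1}=1-d_k^2/2$. With $Z_n=\rho_1\cdots\rho_n$, the arithmetic–geometric mean inequality gives

$$n^{-1/(2n)}\,Q(Z_n\le n)\le\int Z_n^{-1/(2n)}\,dQ\le1-\frac1{2n}\sum_{k\le n}d_k^2.$$

Since $R(Z_n>n)\le1/n$ and $Q\ll R$, the left side tends to $1$. So the Cesàro means of $d_k^2$ tend to $0$, and $d_k\to0$ by monotonicity. Finally, $\delta(P_n)\le d_{n+1}$ for $n\ge1$. ∎

**Lemma 8 (stability).** *If $P'$ is a scaling of $P$, then for every $K\ge2$,*

$$\|P-P'\|\le K\big(\delta(P)+\delta(P')\big)+\omega_P(1/K).$$

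*Proof.* Write $P'=e^{u-v}P$. For every $t\in\mathbb R$,

$$(P'-P)(v\le t<u)+(P-P')(u\le t<v)=(P'-P)(u>t)-(P'-P)(v>t).$$

Both terms on the left are nonnegative. The right side involves only marginals, and is at most $\delta(P)+\delta(P')$.

On $\{u<v\}$, the measure $P-P'$ is positive, is dominated by $P$, and has mass $\|P-P'\|$. This set is covered by the sets $\{u\le t<v\}$ for $t\in\mathcal T$, together with

$$E=\{u<v,\ [u,v)\cap\mathcal T=\emptyset\}.$$

For fixed $y$, membership in $E$ confines $u(x)$ to an interval disjoint from $\mathcal T$. By (10), $(\mu\otimes\nu)(E)\le1/K$. Summing the bounds proves the lemma. ∎

**Lemma 9 (no concentration).** *Suppose that $Q\in\mathcal C$ and $Q\ll R\ll\mu\otimes\nu$. If $S_n$ are scalings of $R$ with $\delta(S_n)\to0$, then*

$$\lim_{s\to0}\limsup_{n\to\infty}\omega_{S_n}(s)=0.$$

*Proof.* For $L\ge1$, put

$$\varepsilon(L)=L^{-1}+L^{-1/2}+\sup\{Q(A):R(A)\le e^{-\sqrt L}\}.$$

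Since $Q\ll R$, $\varepsilon(L)\to0$ as $L\to\infty$. Let $S=e^wR$ be a scaling, with $w=u-v$, and put $\eta=\delta(S)+\varepsilon(L)$.

Say that $(x,y)$ *crosses* an interval if that interval lies in the closed segment with endpoints $u(x)$ and $v(y)$. We first show that, for every $J=[t,t+L]$,

$$S(w>0\text{ and $J$ is crossed})\le\eta,\qquad Q(J\text{ is crossed})\le2\eta.\tag{11}$$

Let $G(z)=\max(0,\min(1,(z-t)/L))$ and $F=G(u)-G(v)$. We have three estimates.

- Since $0\le G\le1$, comparing marginals gives $\int F\,dS-\int F\,dQ\le\delta(S)$.
- Since $F^-\le w^-/L$, we have $\int F^-dS\le L^{-1}\int w^-e^w\,dR\le L^{-1}$.
- Since $F^+\le\min(1,w^+/L)$ and $R(w>\sqrt L)\le e^{-\sqrt L}$, we have $\int F^+dQ\le\varepsilon(L)-L^{-1}$.

Adding them gives $\int F^+dS+\int F^-dQ\le\eta$. Also $\int F^+dQ\le\eta$. If $J$ is crossed, then $F=\operatorname{sgn}w=\pm1$. This proves (11).

Now fix $K$, take the quantile set $\mathcal T$ of $u$, and let

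$$B=\{x:\operatorname{dist}(u(x),\mathcal T)>L\}.$$

By (10), the pairs whose segment misses $\mathcal T$ form a set of $\mu\otimes\nu$-measure at most $1/K$. If $x\in B$ and the segment contains some $t\in\mathcal T$, then $(x,y)$ crosses $[t-L,t]$ or $[t,t+L]$. Hence

$$\mu(B)=Q(B\times\mathsf Y)\le4K\eta+\omega_Q(1/K).$$

If $x\notin B$ and $w(x,y)>3L$, then $(x,y)$ crosses $[t-2L,t-L]$ for some $t\in\mathcal T$. Therefore

$$S(w>3L)\le\mu(B)+\delta(S)+K\eta\le6K\eta+\omega_Q(1/K).$$

It follows that

$$\omega_S(s)\le e^{3L}\omega_R(s)+6K\big(\delta(S)+\varepsilon(L)\big)+\omega_Q(1/K).$$

Take $S=S_n$, and let $n\to\infty$, $s\to0$, $L\to\infty$, $K\to\infty$, in this order. ∎

*Proof of Theorem 2.* (a) A total variation limit of the iterates is absolutely continuous with respect to $R$. It has first marginal $\mu$ by the odd iterates, and second marginal $\nu$ by the even ones. This proves necessity.

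Conversely, let $Q\in\mathcal C$ with $Q\ll R$. Then $\mu\ll\lambda_1$ and $\nu\ll\lambda_2$. Any measure dominated by $\lambda_1\otimes\lambda_2$, with marginals dominated by $\mu$ and $\nu$, is concentrated on

$$\{d\mu/d\lambda_1>0\}\times\{d\nu/d\lambda_2>0\}.$$

It is therefore dominated by $\mu\otimes\nu$. With Lemma 4, this gives $Q\ll P_2\ll\mu\otimes\nu$.

For $k\ge3$ we can thus choose $\rho_k$ strictly positive. So the measures $P_n$, $n\ge2$, are scalings of one another. By Lemmas 7 and 8,

$$\limsup_{m,n\to\infty}\|P_m-P_n\|\le\limsup_{n\to\infty}\omega_{P_n}(1/K).$$

By Lemma 9, with $P_2$ as reference measure, the right side tends to $0$ as $K\to\infty$. So $(P_n)$ converges to some $P_\infty$.

(b) Take $Q=\mu\otimes\nu$, so that $P_2\sim\mu\otimes\nu$. The densities $dP_n/dP_2$ have the form $a_n(x)b_n(y)$. Along a subsequence they converge to $Z=dP_\infty/dP_2<\infty$ on a set $\Gamma$ of full $\mu\otimes\nu$-measure.

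By Fubini's theorem, we can choose $(x_0,y_0)\in\Gamma$ such that $Z(x_0,y_0)>0$ and both sections of $\Gamma$ through this point have full measure. Then, almost everywhere,

$$Z(x,y)=\frac{Z(x,y_0)\,Z(x_0,y)}{Z(x_0,y_0)},$$

because each $a_nb_n$ satisfies this identity. Since $P_2=\rho_1(x)\rho_2(y)R$, the limit has the required form.

For uniqueness, let $P=fgR$ and $P'=f'g'R$ be couplings. Then $f,f'>0$ $\mu$-a.s. and $g,g'>0$ $\nu$-a.s. So $P'$ is a scaling of $P$. Also $P\ll\mu\otimes\nu$, as in (a). Lemma 8 gives $\|P-P'\|\le\omega_P(1/K)\to0$. ∎

**Corollary 10.** *Let $p:\mathsf X\times\mathsf Y\to(0,\infty)$ be measurable. The Schrödinger system*

$$f(x)\int p(x,y)g(y)\,\nu(dy)=1\quad\mu\text{-a.e.},\qquad g(y)\int p(x,y)f(x)\,\mu(dx)=1\quad\nu\text{-a.e.}$$

*has a positive finite solution if and only if $a(x)b(y)p(x,y)\in L^1(\mu\otimes\nu)$ for some positive measurable $a,b$. The solution is a.e. unique up to $(f,g)\mapsto(cf,g/c)$.*

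*Proof.* For necessity take $(a,b)=(f,g)$. For sufficiency apply Theorem 2(b) to $R\propto abp\,\mu\otimes\nu$. That theorem also determines $f(x)g(y)$ almost everywhere, which determines the factors up to a constant. ∎

The condition holds whenever $\int p(x,y)\,\nu(dy)<\infty$ for $\mu$-a.e. $x$.

## 6. Proof of Theorem 3

Let $\mathcal S(Q)$ be the set of probability measures $\exp(\sum_i\varphi_i)\,Q$, where each $\varphi_i$ is bounded and $\mathcal F_i$-measurable. Closures are taken in total variation.

**Lemma 11.** *Let $Q,Q'\in\mathcal C$ be equivalent, with $Q'\in\overline{\mathcal S(Q)}$ and $Q\in\overline{\mathcal S(Q')}$. Then there is $R\sim Q$ whose cyclic IPFP has both $Q$ and $Q'$ as accumulation points.*

*Proof.* Multiplying by a fixed bounded factor $\exp(\sum_i\varphi_i)$ and normalising is a continuous operation that preserves $\mathcal S(Q)$. Hence $\mathcal S(Q')\subset\overline{\mathcal S(Q)}$. By symmetry, the two closures coincide. Put

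$$\mathcal R=\{R\in\overline{\mathcal S(Q)}:R\sim Q\}.$$

Both $\mathcal S(Q)$ and $\mathcal S(Q')$ are dense subsets of $\mathcal R$.

Identify $R$ with its density $r\in L^1(Q)$. The function $r\mapsto Q(r=0)=\inf_{t>0}\int(1-tr)^+dQ$ is upper semicontinuous. So $\mathcal R$ is a $G_\delta$ subset of a complete metric space, and hence a Baire space.

One IPFP step is the map $r\mapsto r/E_Q[r|\mathcal F_i]$. It is $L^1$-continuous on strictly positive densities: the images of a convergent sequence converge in probability and have integral $1$, so Scheffé's lemma applies. Thus $R\mapsto P_n$ is continuous on $\mathcal R$.

If $R\in\mathcal S(Q)$, then $\log(dQ/dR)$ has the same integral under every $\tilde Q\in\mathcal C$ with $\tilde Q\ll R$. So $H(\tilde Q|R)=H(\tilde Q|Q)+H(Q|R)$, and $Q$ is the I-projection of $R$. By Theorem 1, $P_n\to Q$. Therefore each set

$$\{R\in\mathcal R:\ \|P_n-Q\|<1/j\text{ for some }n\ge j\},\qquad j\ge1,$$

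is open and dense. The same holds with $Q'$ in place of $Q$. Take $R$ in the intersection of all these sets. ∎

It remains to construct distinct $Q,Q'$ satisfying these hypotheses.

### (a) The circle

We use an irrational rotation, as in a well-known example of Ambrosio and Pratelli [1]. Fix an irrational $\alpha$. For $0<s<1$, let $Q_s$ be the law of $(U,U+\alpha\xi)$, where $U$ is uniform on $\mathbb R/\mathbb Z$ and $\xi$ is an independent Bernoulli$(s)$ variable. These measures are equivalent and have uniform marginals. We show that $Q_{s'}\in\overline{\mathcal S(Q_s)}$ for all $s,s'$.

The density $dQ_{s'}/dQ_s$ equals $c_0=(1-s')/(1-s)$ on $\{y=x\}$ and $c_1=s'/s$ on $\{y=x+\alpha\}$. Put $\kappa=c_1/c_0$. Let $J$ be an open arc of length $\varepsilon$, and let

$$k(x)=\min\{k\ge0:x-k\alpha\in J\}.$$

This function is bounded, because finitely many of the arcs $J+k\alpha$ cover the circle. It satisfies $k(x+\alpha)=k(x)+1$ when $x+\alpha\notin J$. For $\eta>0$, define

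$$a(x)=c_0\kappa^{-k(x)},\qquad b(y)=\begin{cases}\kappa^{k(y)},&y\notin J,\\ \eta,&y\in J.\end{cases}$$

Then $\log a$ and $\log b$ are bounded, and $abQ_s=Q_{s'}$ on $\{y\notin J\}$. As $\eta\to0$, the normalisation of $abQ_s$ converges to $Q_{s'}(\,\cdot\mid y\notin J)$. This measure is at distance $\varepsilon$ from $Q_{s'}$, and $\varepsilon$ is arbitrary.

### (b) Three marginals

We build on Simons' observation [25] that the mean of a sum of three nonintegrable variables is not determined by their marginals. On $\Omega=\{0,1,2,\dots\}^3$, put

$$w(x_1,x_2,x_3)=u(x_1)+u(x_2)+u(x_3),\qquad u(k)=(-1)^k(2^{k+1}-1).$$

The values of $w$ are odd integers, so $|w|\ge1$. Call a finite signed measure $\Delta$ on $\Omega$ *admissible* if its three marginals vanish and $w(\mathbf x)\Delta(\mathbf x)\ge0$ for all $\mathbf x$. We construct an admissible $\Delta$ that vanishes nowhere.

Let $\sigma(\mathbf x)$ be the average of the Dirac masses at the six permutations of $\mathbf x$. Put $\sigma_0=\sigma(0,0,0)$, and $\sigma_k=\sigma(k-1,k-1,k)$ for $k\ge1$. Then:

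- the marginals of $\sigma_0$ are $\delta_0$, and $w=3$ on its support;
- the marginals of $\sigma_k$ are $(2\delta_{k-1}+\delta_k)/3$, and $w=(-1)^k$ on its support.

It follows that

$$\Delta_0=\tfrac13\sigma_0+\sum_{k\ge1}\big(-\tfrac12\big)^k\sigma_k$$

is admissible and nonzero on the support of every $\sigma_k$.

Let $\mathbf x$ lie outside these supports. By induction on $k$, every $\delta_k$ is a finite linear combination of the marginals of the $\sigma_j$. So some finite linear combination $m_{\mathbf x}$ of the $\sigma_j$ has the same marginals as $\sigma(\mathbf x)$. For small $t>0$,

$$\Delta_{\mathbf x}=\Delta_0+t\,\operatorname{sgn}(w(\mathbf x))\,\big(\sigma(\mathbf x)-m_{\mathbf x}\big)$$

is admissible and nonzero at $\mathbf x$. A norm-summable combination of $\Delta_0$ and all the $\Delta_{\mathbf x}$, with positive coefficients, is the required $\Delta$.

Now put

$$Q=\frac{c\,\Delta}{e^w-1},\qquad Q'=e^wQ=Q+c\Delta.$$

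The measure $Q$ is strictly positive. It is finite because $|e^w-1|\ge1-e^{-1}$, and we choose $c>0$ to normalise it. Then $Q$ and $Q'$ are distinct, strictly positive probability measures with the same marginals.

Finally, replace $u(k)$ by $-L$ for all $k>M$. This gives a bounded function, and hence an element of $\mathcal S(Q)$ after normalisation. As $L\to\infty$, this element converges to $Q'$ conditioned on $\{0,\dots,M\}^3$. Letting $M\to\infty$ shows that $Q'\in\overline{\mathcal S(Q)}$. The same argument with $-u$ gives $Q\in\overline{\mathcal S(Q')}$. Lemma 11 completes the proof. ∎

## 7. Feynman–Kac measures

Let $R$ be the reference diffusion of [16], with drift $\mathsf b$ and invertible diffusion matrix $\mathsf a$. Put $R^V=\exp(\int_0^TV(t,X_t)\,dt)\,R$, where the weight is assumed to be defined and finite $R$-a.e.

Prescribe marginals $\mu_0,\mu_T$. Assume that the time-zero marginal of $R^V$ is σ-finite and dominates $\mu_0$. Then the first fitting step from $R^V$ gives a probability measure $P_1$, even if $R^V$ has infinite mass. We take $P_1$ as reference measure. This changes the entropy of every feasible law by the same constant $H(\mu_0|R_0^V)$, when that constant is finite. Every iterate $P_n$ has the form (1), for some $f_n,g_n$.

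**Corollary 12.**

*(a) Suppose that some path law with marginals $\mu_0,\mu_T$ has finite entropy relative to $P_1$. Then the Feynman–Kac measures $P_n$ converge to the Schrödinger bridge $P^*$. Their drifts $\mathsf b^n$ converge to its drift $\mathsf b^*$:*

$$E_{P^*}\int_0^T(\mathsf b^n_t-\mathsf b^*_t)\cdot\mathsf a^{-1}(t,X_t)(\mathsf b^n_t-\mathsf b^*_t)\,dt\le2H(P^*|P_n)\longrightarrow0.$$

*(b) Suppose that the law of $(X_0,X_T)$ under $R^V$ has a positive finite Lebesgue density, and that $\mu_0,\mu_T$ are absolutely continuous. Then, with no entropy assumption, exactly one measure of the form (1) has these marginals, and $P_n$ converges to it in total variation.*

*Proof.* (a) Theorem 1 applies on path space, with the σ-algebras $\sigma(X_0)$ and $\sigma(X_T)$. Since $P_n\ll R$, Girsanov's theorem shows that $X$ has a drift under $P_n$, and diffusion matrix $\mathsf a$.

We use the following result of [17]. Suppose that $X$ is a continuous semimartingale with drift $\mathsf b'$ and diffusion matrix $\mathsf a$ under a probability measure $P'$, and that $H(P|P')<\infty$. Then under $P$ it has drift $\mathsf b'+\mathsf a\beta$, with

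$$\tfrac12E_P\int_0^T\beta_t\cdot\mathsf a\beta_t\,dt\le H(P|P').$$

Apply this with $P'=P_n$ and $P=P^*$.

(b) Apply Theorem 2(b) to the endpoint law of $P_1$. Every iterate, and every feasible measure of the form (1), has a density of the form $f(X_0)g(X_T)$ with respect to $P_1$. So existence, uniqueness and total variation distances transfer from the endpoint laws to path space. ∎

Whenever $H(P_n|R)$ is finite, [16] identifies $\mathsf b^n$ as $\mathsf b+\mathsf a\widetilde\nabla\log g_n(t,X_t)$. Here $g_n(t,x)$ is given by the Feynman–Kac formula and $\widetilde\nabla$ is the extended gradient of that paper. Part (a) then computes the optimal drift from the marginals, as a limit of these explicit drifts. The same proof covers any finite number of observation times.
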